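\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{setup}[thm]{}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newcommand{\OO}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\newcommand{\GG}{\mathcal G}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\ch}{ch}

\title[The canonical map in every dimension]{A Miyaoka--Yau type inequality and the canonical map in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth complex projective variety of dimension $n\ge 2$ and $H$ a very ample divisor. We prove that $L=K_X+(2n+2)H$ satisfies $L^n\le C_n\,h^0(L)$, with an explicit constant depending only on $n$. If $K_X-32n^3(n+1)^2H$ is pseudo-effective, we prove that the canonical map of $X$ is birational and that $\vol(X)\le 2C_n\,p_g(X)$. Analogous statements hold when any nef divisor is added to $K_X$.
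\end{abstract}
\maketitle

\section*{\rm Introduction}

This paper concerns the canonical map $\phi_1$ of a complex projective variety of arbitrary dimension. For surfaces, Beauville \cite{Be} bounded the degree of $\phi_1$ and the genus of its fibers. For Gorenstein minimal 3-folds, M.~Chen \cite{Ch} bounded the genus of the fibers when $p_g$ is large, Chen and Hacon \cite{CH} removed the condition on $p_g$, and Hacon \cite{Ha} bounded the degree. See \cite{DH} for recent bounds. Chen and Jiang \cite{CJ} showed that the fibers are unbounded without the Gorenstein condition, and asked what happens in dimension $n\ge4$.

These boundedness theorems all rest on the Miyaoka--Yau inequality, which for Gorenstein minimal 3-folds gives $K_X^3\le72\chi(\omega_X)$ (\cite{Mi}). It produces canonical forms out of volume, which vanishing theorems alone do not do. For $n\ge4$ it controls $c_2\cdot K_X^{n-2}$, and this no longer determines $\chi(\omega_X)$. We prove a substitute that holds for all smooth projective varieties. For $n\ge2$, set
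$$C_n:=(4n^3)^n\,(2n+1)!,\qquad t_n:=32\,n^3(n+1)^2 .$$

\begin{thm}\label{T:main}
Let $X$ be a smooth projective variety of dimension $n\ge2$, $H$ a very ample divisor and $B$ a nef divisor on $X$. Denote by $L$ the ample divisor $K_X+B+(2n+2)H$.

(1) One has $L^n\le C_n\,h^0(X,L)$.

(2) If $K_X+B-t_nH$ is pseudo-effective, then
$$h^0(X,K_X+B-H)\ge \frac{L^n}{2C_n}>0 .$$
In particular $|K_X+B|$ defines a birational map.
\end{thm}

The main case is $B=0$. There is then no bound on the size of $K_X$ relative to $H$, and (2) produces sections of a \emph{negative} twist of $K_X$.

\begin{thm}\label{T:can}
Let $X$ and $H$ be as above and $L=K_X+(2n+2)H$.

(1) One has
$$\vol(X)\le L^n\le C_n\Bigl(\min\{p_g(X),\chi(\omega_X)\}+(6n+2)\,H\cdot L^{n-1}\Bigr).$$

(2) If $K_X-t_nH$ is pseudo-effective, then $\phi_1$ is birational and $\vol(X)\le2C_n\,p_g(X)$.

(3) If $p_g(X)\le1$, or $\phi_1$ is of fiber type, or $\phi_1$ has degree at least $2$, then $X$ is covered by curves $\Gamma$ with $K_X\cdot\Gamma<t_n\,H\cdot\Gamma$.
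\end{thm}

Thus the exceptional behavior of $\phi_1$ studied in \cite{Be,Ch,CH,Ha} forces a bound depending only on $n$, in every projective embedding. For instance, if $X$ has Picard number one, degree $d$ and sectional genus $g$, then $\phi_1$ is birational as soon as $2g-2\ge(t_n+n-1)d$.

\begin{rem}
We know of no earlier inequality like \ref{T:can}(1) for arbitrary smooth varieties of dimension $n\ge4$. Its error term cannot be omitted (Example \ref{E:prod}). The constants are surely not optimal. We do not prove an unconditional bound for the degree or the fibers of $\phi_1$, as asked for in \cite{CJ}.
\end{rem}

The proof has two parts. In Section \ref{S:1} we show that the normal bundle of $X$ carries a fixed fraction of the positivity of its determinant. This uses a logarithmic form of an identity of Libgober and Wood \cite{LW}. That identity was combined with sign conditions on the $\chi_y$-genus by P.~Li \cite{Li}, for K\"ahler hyperbolic manifolds. In Section \ref{S:2} we turn this positivity into sections, by comparing the $p$-th infinitesimal neighborhood of $X$ with its Frobenius preimage in characteristic $p$. Comparing these two thickenings is a familiar device in local cohomology; see \cite{BBLSZ}. Section \ref{S:3} combines the two estimates.

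\section{\rm Positivity of the normal bundle}\label{S:1}

\begin{setup}\label{S:set} {\bf Setting up.}
Put $N=2n+1$. After a general projection or a linear inclusion, we have $X\subset P=\PP^N$ with $\OO_X(1)=\OO_X(H)$. The normal bundle $\NN$ has rank $n+1$. Since $\NN(-1)$ is a quotient of $T_P(-1)|_X$, it is globally generated, and $\NN$ is ample.

Let $\pi:S=\PP(\NN)\to X$ be the bundle of rank one quotients and $\xi$ its tautological class. We omit $\pi^*$ from the notation. Then $\dim S=2n=N-1$, $\xi$ is ample and $\xi-H$ is nef.

Choose $N+1$ general hyperplanes. They cut on $X$ a simple normal crossing divisor $D=D_0+\dots+D_N$. Put $E=\Omega^1_X(\log D)$. The logarithmic cotangent bundle of $P$ along these hyperplanes is trivial, so transversality gives an exact sequence
$$0\longrightarrow\NN^\vee\longrightarrow\OO_X^{\oplus N}\longrightarrow E\longrightarrow0 .$$
Throughout, $c_j$ denotes $c_j(E)$. The sequence shows that
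$$c_j=\pi_*(\xi^{n+j})\quad(0\le j\le n),\qquad c_1=\det\NN=K_X+(2n+2)H .$$
The divisor $c_1-(n+1)H=\det(\NN(-1))$ is globally generated, so $c_1$ is ample. Computing on $S$, we see that $c_n>0$, that $c_{n-2}H^2\le c_n$, and that
\begin{equation}\label{E:pos}
c_j\cdot A_1\cdots A_{n-j-1}\cdot\Delta\ge0
\end{equation}
whenever $0\le j<n$, the $A_i$ are nef and $\Delta$ is pseudo-effective.
\end{setup}

\begin{lem}\label{L:sign}
Put $G=(n+1)H$. For $0\le r\le n$ we have
$$h_r:=(-1)^{n-r}\chi\bigl(X,\textstyle\bigwedge^rE\otimes\OO(-G)\bigr)\ge0 .$$
\end{lem}
\begin{proof}
The weight filtration of $\bigwedge^rE=\Omega^r_X(\log D)$ has graded pieces $\bigoplus_{|J|=s}\Omega^{r-s}_{D_J}$, where $D_J=\bigcap_{i\in J}D_i$ is smooth of dimension $n-s$. The Akizuki--Nakano theorem (\cite[Theorem 4.2.3]{La}) gives $H^q(D_J,\Omega^{r-s}_{D_J}(-G))=0$ for $(r-s)+q<n-s$. Hence $H^q(X,\bigwedge^rE(-G))=0$ for $r+q<n$.

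Since $\det E=K_X+D$ and $D\sim2G$, the Serre dual of $\bigwedge^rE(-G)$ is $\bigwedge^{n-r}E(-G)$. So the same groups vanish for $r+q>n$, and only $q=n-r$ contributes to the Euler characteristic.
\end{proof}

\begin{prop}\label{P:LW}
One has $c_1c_{n-1}\le2n^2c_n$.
\end{prop}
\begin{proof}
Let $a_1,\dots,a_n$ be the Chern roots of $E$. We have $\td(T_X)=\td(T_P|_X)/\td(\NN)$ and $1/\td(\NN)=\td(E^\vee)$. Therefore
$$e^{-G}\td(T_X)=W\prod_{i=1}^n\frac{a_i}{e^{a_i}-1},$$
where
$$W=\Bigl(\frac{H}{2\sinh(H/2)}\Bigr)^{2n+2}=1-\frac{n+1}{12}H^2+\cdots .$$
For a variable $u$,
$$\sum_r(-1)^{n-r}e^{(r-n/2)u}\ch\bigl(\textstyle\bigwedge^rE\bigr)=\displaystyle\prod_{i=1}^n\bigl(e^{a_i+u/2}-e^{-u/2}\bigr).$$
Put $q(a)=\frac a2\coth\frac a2=1+\frac{a^2}{12}+\cdots$. The Riemann--Roch theorem now reads
$$\sum_rh_r\,e^{(r-n/2)u}=\int_XW\prod_{i=1}^n\Bigl(a_i\cosh\frac u2+2q(a_i)\sinh\frac u2\Bigr).$$
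The constant terms give $\sum h_r=c_n$. The coefficients of $u^2$ give
\begin{align*}
\frac12\sum_rh_r\Bigl(r-\frac n2\Bigr)^2
&=\frac n8c_n+\int_XW\sum_{i<k}q(a_i)q(a_k)\prod_{l\ne i,k}a_l\\
&=\frac n8c_n+\frac{c_1c_{n-1}-nc_n}{12}-\frac{n+1}{12}c_{n-2}H^2 .
\end{align*}
Here we used $\sum_{i\ne k}a_i^2\prod_{l\ne i,k}a_l=c_1c_{n-1}-nc_n$, the sum being over ordered pairs. Thus
$$c_1c_{n-1}=6\sum_rh_r\Bigl(r-\frac n2\Bigr)^2-\frac n2c_n+(n+1)c_{n-2}H^2 .$$
By Lemma \ref{L:sign}, the sum over $r$ is at most $\frac{n^2}4c_n$. Since $c_{n-2}H^2\le c_n$ and $n\ge2$, we get
$$c_1c_{n-1}\le\frac{3n^2+n+2}2\,c_n\le2n^2c_n .\qedhere$$
\end{proof}

\begin{thm}\label{T:normal}
Put $R=4n^3$. The class $R\xi-c_1$ is pseudo-effective on $S$. Consequently, for $0\le j<n$ and nef divisors $A_1,\dots,A_{n-j-1}$ on $X$,
\begin{equation}\label{E:step}
c_1\,c_j\cdot A_1\cdots A_{n-j-1}\le R\,c_{j+1}\cdot A_1\cdots A_{n-j-1}.
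\end{equation}
\end{thm}
\begin{proof}
Siu's criterion (\cite[Theorem 2.2.15]{La}) says that a difference $M-M'$ of nef $\mathbb Q$-divisors on a projective variety of dimension $d$ is big if $M^d>d\,M^{d-1}M'$. Apply it on $S$ with $M=\rho\xi$ and $M'=c_1$, where $\rho>0$ is rational. The condition becomes $\rho c_n>2n\,c_1c_{n-1}$. By Proposition \ref{P:LW} it holds for every $\rho>R$. So $R\xi-c_1$ is pseudo-effective. Intersecting it with the product of nef classes $\xi^{n+j}A_1\cdots A_{n-j-1}$ gives \eqref{E:step}.
\end{proof}

\section{\rm Frobenius thickenings}\label{S:2}

\begin{setup} {\bf Setting up.}
We keep the notation of \ref{S:set}. Fix an ample divisor $A$ on $X$ and an integer $m\ge0$. We write $A$ also for the corresponding line bundle. Define
$$\Phi=\sum_{i=0}^n\binom Ni c_{n-i}A^i,\qquad
\Psi=\sum_{i=0}^{n-1}\binom{N-1}i c_{n-1-i}A^iH .$$
Let $Y=X\cap P'$ be a smooth hyperplane section. It is connected because $n\ge 2$. Its normal bundle in $P'\cong\PP^{N-1}$ is $\NN|_Y$.
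\end{setup}

\begin{setup}\label{S:red} {\bf Reduction to characteristic $p$.}
Choose a finitely generated subring $\Lambda\subset\mathbb C$ over which $X\subset P$, $P'$ and $A$ are defined. After localizing $\Lambda$, we may assume the following.

(i) The models of $X$ and $Y$ are smooth over $\Lambda$, with geometrically connected fibers.

(ii) The vector bundle $\NN\oplus A$ is ample over $\Lambda$.

(iii) The number $h^0(K_X+A+(N-m)H)$ is the same on all fibers.

Apply Serre's vanishing theorem over $\Lambda$ to $\PP(\NN\oplus A)$ and to its restriction over $Y$. By flatness and base change, there is an integer $l_0$ such that, on \emph{every} fiber and for all $i>0$ and $l\ge l_0$,
\begin{equation}\label{E:van}
\begin{split}
H^i\bigl(X,\omega_X\otimes\Sym^l(\NN\oplus A)\bigr)&=0,\\
H^i\bigl(Y,\omega_Y\otimes\Sym^l(\NN\oplus A)|_Y\bigr)&=0 .
\end{split}
\end{equation}

Every sufficiently large prime $p$ is the residue characteristic of a closed point of $\operatorname{Spec}\Lambda$. Take such a prime $p\ge l_0$ and pass to the geometric fiber over such a point. In the next two lemmas, all our symbols refer to this fiber.

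Let $I$ be the ideal sheaf of $X$ in $P$, and $F:P\to P$ the absolute Frobenius morphism. Regard $A^{-1}$ as a sheaf on $P$ and put
$$\GG=F^*(A^{-1}),\qquad\GG'=\GG/I^p\GG .$$
The sheaf $\GG$ is a line bundle on $F^{-1}(X)$, which is defined by the Frobenius power $I^{[p]}$. Its restriction to $X$ is $A^{-p}$. Since $I^{[p]}\subset I^p$, the sheaf $\GG'$ is a line bundle on the subscheme defined by $I^p$.
\end{setup}

\begin{lem}\label{L:upper}
One has
$$h^n(P,\GG'(mp))\le p^N\,h^0\bigl(X,K_X+A+(N-m)H\bigr).$$
\end{lem}
\begin{proof}
The kernel of $\GG\to\GG'$ is supported on $X$, so it has no cohomology in degree $n+1$. Hence $h^n(\GG'(mp))\le h^n(\GG(mp))$.

The monomials $x_0^{e_0}\cdots x_N^{e_N}$ with $0\le e_i<p$ and degree divisible by $p$ give the standard splitting
$$F_*\OO_P\cong\bigoplus_{j=0}^N\OO_P(-j)^{\oplus b_j},\qquad\sum_jb_j=p^N .$$
We have $\GG(mp)=F^*(A^{-1}(m))$, the morphism $F$ is finite and flat, and the ground field is perfect. The projection formula and Serre duality therefore give
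\begin{align*}
h^n(P,\GG(mp))&=\sum_{j=0}^Nb_j\,h^n\bigl(X,A^{-1}(m-j)\bigr)\\
&=\sum_{j=0}^Nb_j\,h^0\bigl(X,K_X+A+(j-m)H\bigr).
\end{align*}
As $H$ is effective, the last $h^0$ is largest for $j=N$.
\end{proof}

\begin{lem}\label{L:lower}
With an implied constant independent of $p$,
$$h^n(P,\GG'(mp))\ge\frac{p^N}{N!}\,(\Phi-mN\Psi)-O(p^{N-1}).$$
\end{lem}
\begin{proof}
The $I$-adic filtration of $\GG'$ has graded pieces
$$\Sym^j(\NN^\vee)\otimes A^{-p},\qquad0\le j<p .$$
Because $j<p$, the Serre dual of the $j$-th piece is $\omega_X\otimes\Sym^j\NN\otimes A^p$. This is a direct summand of $\omega_X\otimes\Sym^{j+p}(\NN\oplus A)$. By \eqref{E:van}, each graded piece has cohomology only in degree $n$. Therefore
$$h^n(\GG')=\sum_{j=0}^{p-1}\chi\bigl(X,\omega_X\otimes\Sym^j\NN\otimes A^p\bigr).$$

By flatness these Euler characteristics can be computed over $\mathbb C$. By Riemann--Roch on $S$, the function $\chi(\omega_X\otimes\Sym^j\NN\otimes A^b)$ is a polynomial in $(j,b)$ whose part of top degree is
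$$\frac{(j\xi+bA)^{N-1}}{(N-1)!}=\sum_{i=0}^n\frac{j^{N-1-i}\,b^i}{(N-1-i)!\,i!}\,c_{n-i}A^i .$$
Setting $b=p$ and summing over $j$, we get
\begin{equation}\label{E:X}
h^n(\GG')=\frac{p^N}{N!}\Phi+O(p^{N-1}).
\end{equation}

The restriction $\GG''=\GG'|_{P'}$ is a line bundle on the subscheme of $P'$ defined by the $p$-th power of the ideal of $Y$. Its graded pieces are the restrictions to $Y$ of those of $\GG'$. The same computation on $Y$ gives
\begin{equation}\label{E:Y}
h^{n-1}(\GG'')=\frac{p^{N-1}}{(N-1)!}\Psi+O(p^{N-2}).
\end{equation}

The equation of $P'$ is a non-zero-divisor on the graded pieces of $\GG'$, and hence on $\GG'$. From the exact sequence
$$0\longrightarrow\GG'(i-1)\longrightarrow\GG'(i)\longrightarrow\GG''(i)\longrightarrow0$$
we obtain
$$h^n(\GG'(i))\ge h^n(\GG'(i-1))-h^{n-1}(\GG''(i)).$$
A linear form that does not vanish identically on $Y$ gives an injection $\GG''(i-1)\to\GG''(i)$ whose cokernel has support of dimension $n-2$. So $h^{n-1}(\GG''(i))\le h^{n-1}(\GG'')$ for all $i\ge0$. Summing over $1\le i\le mp$, we find
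$$h^n(\GG'(mp))\ge h^n(\GG')-mp\,h^{n-1}(\GG'').$$
Now apply \eqref{E:X} and \eqref{E:Y}.
\end{proof}

We return to the complex variety $X$.

\begin{thm}\label{T:frob}
For every ample divisor $A$ and every integer $m\ge0$,
$$N!\;h^0\bigl(X,K_X+A+(N-m)H\bigr)\ge\Phi-mN\Psi .$$
\end{thm}
\begin{proof}
Combine Lemmas \ref{L:upper} and \ref{L:lower} with \ref{S:red}(iii), divide by $p^N$, and let $p$ tend to infinity.
\end{proof}

\section{\rm Adjoint systems and the canonical map}\label{S:3}

\begin{setup} {\bf Proof of Theorem \ref{T:main}.}
Take $A=B+H$, which is ample. Then $L=c_1+B=K_X+A+NH$ is ample. Repeated use of \eqref{E:step} gives $c_1^{n-i}A^i\le R^{n-i}c_{n-i}A^i$. Since these numbers are non-negative,
\begin{equation}\label{E:vol}
L^n\le(c_1+A)^n\le\sum_{i=0}^n\binom niR^{n-i}c_{n-i}A^i\le R^n\Phi .
\end{equation}
Theorem \ref{T:frob} with $m=0$ gives $\Phi\le N!\,h^0(L)$. As $C_n=R^nN!$, this proves (1).

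Assume that $K_X+B-t_nH$ is pseudo-effective. Then so is
$$c_1+A-t_nH=(K_X+B-t_nH)+(2n+3)H .$$
By \eqref{E:pos} and \eqref{E:step}, for $0\le i\le n-1$,
$$t_n\,c_{n-1-i}A^iH\le c_{n-1-i}A^i(c_1+A)\le R\bigl(c_{n-i}A^i+c_{n-1-i}A^{i+1}\bigr).$$
Multiply by $\binom{N-1}i$ and sum over $i$. Pascal's rule yields
$$t_n\Psi\le R\,\Phi .$$
Now take $m=N+2$, so that $K_X+A+(N-m)H=K_X+B-H$. We have
$$mN=(2n+3)(2n+1)<4(n+1)^2=\frac{t_n}{2R}.$$
Hence $mN\Psi\le\Phi/2$. Theorem \ref{T:frob} and \eqref{E:vol} give
$$h^0(K_X+B-H)\ge\frac\Phi{2\,N!}\ge\frac{L^n}{2C_n}>0 .$$
So $|K_X+B|$ contains a subsystem whose movable part is $|H|$, and it defines a birational map. This proves (2). \qed
\end{setup}

\begin{setup} {\bf Proof of Theorem \ref{T:can}.}
Here $L=c_1$ is ample and globally generated. Since $L-K_X$ is effective, $\vol(X)\le L^n$. So (2) is the case $B=0$ of Theorem \ref{T:main}(2).

Under any of the hypotheses of (3), the divisor $K_X-t_nH$ is not pseudo-effective, by (2). By \cite[Theorem 0.2]{BDPP}, a divisor that is not pseudo-effective has negative degree on the members of some covering family of curves. This proves (3).

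For (1), put $\delta=H\cdot L^{n-1}$. Let $X_r$ be the intersection of $X$ with $r$ general hyperplanes. Since $L-(n+1)H$ is nef, we have $\delta\ge(n+1)^{n-1}\ge n$, and $L^{n-r}H^r\le\delta$ for $1\le r\le n$. An ample and globally generated divisor $M$ on a variety of dimension $d\ge1$ satisfies $h^0(M)\le M^d+d$, and $X_n$ consists of $H^n$ points. Hence
$$h^0\bigl(X_r,(K_X+jH)|_{X_r}\bigr)\le h^0(X_r,L|_{X_r})\le2\delta$$
for $1\le r\le n$ and $j\le2n+2$. Successive restrictions to $X_1$ give
$$p_g(X)\ge h^0(L)-(4n+4)\delta,\qquad h^0(K_X+H)\ge h^0(L)-(4n+2)\delta .$$
Adjunction and Kodaira vanishing give
\begin{align*}
\chi(\omega_X)&=\sum_{r=0}^n(-1)^rh^0\bigl(X_r,(K_X+(r+1)H)|_{X_r}\bigr)\\
&\ge h^0(K_X+H)-2n\delta .
\end{align*}
Thus both $p_g(X)$ and $\chi(\omega_X)$ are at least $h^0(L)-(6n+2)\delta$. Now (1) follows from Theorem \ref{T:main}(1). \qed
\end{setup}

\begin{rem}
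Suppose that $K_X-tH$ is pseudo-effective. If $t\ge t_n$, we may apply Theorem \ref{T:main}(2) to the very ample divisor $\lfloor t/t_n\rfloor H$. It shows that $K_X-\lfloor t/t_n\rfloor H$ is linearly equivalent to an effective divisor. If $t\ge(12n+4)C_n$, then $L^n\ge t\,H\cdot L^{n-1}$ absorbs the error term of \ref{T:can}(1). We obtain an inequality of exactly Miyaoka--Yau shape,
$$0<\vol(X)\le2C_n\,\chi(\omega_X).$$
\end{rem}

\begin{exmp}\label{E:prod}
Let $T$ be a smooth surface with $K_T$ ample and $p_g(T)=0$, and let $C$ be a curve of genus $g\ge2$. For $n\ge3$, the variety $T\times C^{n-2}$ has ample canonical class and $p_g=0$, while its volume tends to infinity with $g$. So the error term in \ref{T:can}(1) is needed. Also, the hypothesis of \ref{T:can}(2) cannot be replaced by largeness of the volume.

Next let $C$ be hyperelliptic, and polarize $X=C^n$ by a very ample divisor of degree $g+3$ on each factor. Then $K_X\equiv\frac{2g-2}{g+3}H$, and $\phi_1$ has degree $2^n$. So $t_n$ cannot be replaced by a number less than $2$.
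\end{exmp}

\begin{exmp}\label{E:sing}
This example is modelled on one of Ein and Lazarsfeld \cite{EL}. On $V=(\PP^1)^3$, fix $a\ge2$ and put
$$L_1=\OO(1,a,a),\quad L_2=\OO(a,1,a),\quad L_3=\OO(a,a,1).$$
Take general divisors $\Delta_1,\Delta_2,\Delta_3$ of degrees $(2a-1,1,1)$, $(1,2a-1,1)$ and $(1,1,2a-1)$. Then $2L_i\sim\Delta_j+\Delta_k$ whenever $\{i,j,k\}=\{1,2,3\}$. These data define a $(\mathbb Z/2)^2$-cover $\sigma:Z\to V$ with $\sigma_*\OO_Z=\OO_V\oplus\bigoplus L_i^{-1}$ (\cite{Pa}). Its only singularities are terminal points of type $\frac12(1,1,1)$, which lie over $\Delta_1\cap\Delta_2\cap\Delta_3$.

For $H=\sigma^*\OO(1,1,1)$ we have $K_Z\sim_{\mathbb Q}(a-\frac32)H$, whereas
$$p_g(Z)=\sum_ih^0(V,K_V+L_i)=0 .$$
So Theorem \ref{T:can}(2) fails, for any value of the threshold, on minimal 3-folds of index $2$ with $H$ ample and globally generated. Passing to a resolution of $Z$, it also fails on smooth 3-folds if $H$ is only big and globally generated.
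\end{exmp}

\begin{setup} {\bf Open problem.}
Let $X$ be smooth and let $H$ be ample and globally generated. Does Theorem \ref{T:main}(1) still hold, with another constant? When $H$ is very ample, is there a number $t$, depending only on $n$, such that $K_X$ is very ample whenever $K_X-tH$ is nef?
\end{setup}

\end{document}
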